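\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{model*}{Input model (IM)}
\newtheorem*{goal*}{Algorithmic goal (AG)}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\disp}{\mathrm{disp}}
\newcommand{\Anc}{\mathrm{Anc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\question}[1]{\begin{center}\fbox{\parbox{0.88\textwidth}{\centering #1}}\end{center}}

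\title{Unique Games with Independent Noise on Arbitrary Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In a unique game every edge of a graph carries a permutation of $k$ labels, and one seeks a vertex labeling that respects as many permutations as possible. If an adversary corrupts a $p$ fraction of a satisfiable game, semidefinite programming finds a labeling that violates an $O(\sqrt{p\log k})$ fraction of the edges. Under the Unique Games Conjecture the square root cannot be avoided. Kolla, Makarychev and Makarychev showed that the loss becomes linear in $p$ when the corrupted edges are chosen independently at random, provided that the average degree is at least about $p^{-3}\log k$. Does independence also help on sparse graphs?

We show that it helps on every graph. Our polynomial-time algorithm violates an expected $O(p\log(1/p)\sqrt{\log k})$ fraction of the edges, with no assumption on degrees or expansion, even if all constraints are chosen after the corrupted edges are known. For fixed $k$ this is within $O(\log(1/p))$ of the noise rate itself, and for $k=2$ no algorithm can go below a constant times that rate.

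The analysis has a parallel in spectral clustering with side information: independent noise cannot concentrate where an embedding is already inaccurate, so the two error rates multiply. Here the same noise causes both errors, and rate $p$ ends up costing about as much as adversarial rate $p^2$.
\end{abstract}

\tableofcontents

\section{Introduction}

Many inference tasks ask for hidden labels of objects when only relations between pairs of objects can be measured. Examples are splitting a network into two camps from friendly and hostile ties, and aligning signals from their relative shifts. The following problem captures both.

\begin{definition}[Unique game]
A unique game consists of a graph $G=(V,E)$ and a permutation $\sigma_e$ of $[k]$ for each edge $e=(u,v)$, where traversing $e$ backwards inverts $\sigma_e$. A labeling $x:V\to[k]$ satisfies $e$ if $\sigma_e(x_u)=x_v$. We write $\viol(x)$ for the number of edges that $x$ does not satisfy.
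\end{definition}

\noindent
The case $k=2$ is the signed form of Max-Cut and Min-UnCut, also known as $\mathbb Z_2$ synchronization. Suppose that some labeling violates a $p$ fraction of the edges. Then one can efficiently find a labeling that violates an $O(\sqrt{p\log k})$ fraction \cite{GW95,CMM06a}. Already for $k=2$, beating the order $\sqrt p$ is hard under the Unique Games Conjecture \cite{Kho02,KKMO07}, a proof of which was recently announced \cite{OAI26}. Standard degree reduction carries this barrier over to bounded degree. The hard instances place their errors with great care, whereas measurement errors often strike independently.

\question{Does the square root disappear when the errors occur at independent random locations?}

\noindent
We study this question in a model where the locations are the only source of randomness.

\begin{model*}
Let $k\ge2$ and $p\in(0,1/2]$.
\begin{enumerate}
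\item An adversary fixes a multigraph $G=(V,E)$ with $n$ vertices and $m$ edges.
\item A set $B\subseteq E$ of noisy edges is drawn. Edges join $B$ independently, each with probability at most $p$.
\item Having seen $B$, the adversary chooses a planted labeling $x^*$ and all the permutations. The only requirement is that $x^*$ satisfies every edge outside $B$.
\end{enumerate}
The algorithm receives the game and $p$, but neither $B$ nor $x^*$.
\end{model*}

\begin{goal*}
Find in polynomial time a labeling $x$ for which $\E[\viol(x)]$ is close to $pm$, the bound met by $x^*$.
\end{goal*}

\noindent
This contains the ``random edges, adversarial constraints'' model of Kolla, Makarychev and Makarychev \cite{KMM11}. Their algorithm violates an $O(p+\eta)$ fraction of the edges, up to a term that vanishes with $k$, when the average degree is $\widetilde\Omega(\eta^{-3}\log k)$. For correlation clustering under the same noise, Makarychev, Makarychev and Vijayaraghavan \cite{MMV15} give an approximation scheme with additive error $O(n\log^3n)$. Both guarantees are empty when the degree is a small constant. To our knowledge, only the worst-case bounds were available for general graphs in that regime, even for $k=2$.

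\question{Can an efficient algorithm achieve a loss nearly linear in $p$ on \emph{every} graph, however sparse?}

\subsection{Our results}

We answer this question positively for every fixed alphabet.

\begin{thm}[Nearly linear loss on every graph]\label{thm:main}
There is a randomized algorithm, running in expected polynomial time, that given a game as in (IM) outputs a labeling $x$ with
\[
\E[\viol(x)]=O\Big(p\log(1/p)\sqrt{\log k}\Big)\cdot m .
\]
The expectation is over $B$ and the coins of the algorithm, and the hidden constant is absolute.
\end{thm}

\begin{table}[h]
\centering
\begin{tabular}{lll}
Algorithm & Assumption on $G$ & Violated fraction\\ \hline
\cite{GW95,CMM06a} & none & $O(\sqrt{p\log k})$\\
\cite{ACMM05,CMM06b} & none & $O(p\sqrt{\log n\log k})$\\
\cite{GT06} & none & $O(p\log n)$\\
\cite{KMM11} & average degree $\widetilde\Omega(p^{-3}\log k)$ & $O(p)$, up to a term vanishing with $k$\\
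Theorem~\ref{thm:main} & none & $O(p\log(1/p)\sqrt{\log k})$
\end{tabular}
\caption{Guarantees at noise rate $p$. The first three rows also hold for adversarial error locations.}
\end{table}

\paragraph{How far one can go.} A linear loss is necessary on every graph that is not too close to a forest.

\begin{prop}[Linear loss is necessary]\label{prop:lower}
Let $k=2$ and let $G$ have average degree at least $3$. Flip each constraint of a satisfiable game on $G$ independently with probability $p\le1/2$. Then $\E[\min_x\viol(x)]\ge pm/50$.
\end{prop}

\noindent
On these instances our expected cost is therefore within $O(\log(1/p))$ of the expected optimum.

\paragraph{Recovery on weak expanders.} Let $\vol(S)$ be the sum of the degrees in $S$. A graph has conductance at least $\varphi$ if every $S$ has at least $\varphi\min\{\vol(S),\vol(V\setminus S)\}$ outgoing edges.

\begin{cor}[Recovering the planted labeling]\label{cor:recovery}
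If $k=2$ and $G$ has conductance at least $\varphi$, the output of Theorem~\ref{thm:main} agrees with $x^*$, up to a global flip, on all but an expected $O(p\log(1/p)/\varphi)$ fraction of the volume.
\end{cor}

\noindent
This is meaningful once $\varphi\gg p\log(1/p)$. The bounds that come from hyperplane rounding, or from the spectral gap through Cheeger's inequality, require $\varphi\gg\sqrt p$.

\begin{remark}[What remains open]
We do not know whether the factors $\log(1/p)$ and $\sqrt{\log k}$ can be removed. In particular, for constant $p$ and $k\to\infty$ our bound says nothing, and on graphs of large degree \cite{KMM11} remains stronger. Our theorem allows parallel edges but not general edge weights.
\end{remark}

\subsection{Related work}

Our analysis has parallels with the work of Fichtenberger, Kapralov, Kochetkova, Lattanzi, Mazzali and Wrzos-Kaminska \cite{FKK25} on clustering with noisy vertex labels. They control misplaced vertices by comparing the spectral embedding of a vertex with those of its neighbors. They then show that a spectral error rate $\epsilon$ and an independent label error rate $\delta$ combine into $\widetilde O(\epsilon\delta)$. Both steps have analogues in our proof. That paper does not consider unique games, and none of its lemmas is needed here.

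The closest earlier work is \cite{KMM11}. From it we take the semidefinite program in which every label has a unit vector, and the idea of improving a solution by moving its planted vectors to a new direction. The rounding in Section~\ref{sec:round} is a variant of theirs, which in turn builds on orthogonal separators \cite{CMM06b}. We also use the random partitions of \cite{CKR04,FRT04} and Maurey's sampling argument \cite{Pis81}. The new ingredients are the reduction to walks in Section~\ref{sec:links} and the analysis in Section~\ref{sec:core}, which copes with strongly dependent noise on those walks.

Independent noise on sparse graphs has been studied for particular families. These include grids and planar graphs \cite{GRSY14,AMM18}, graphs with good tree decompositions \cite{FRS18}, and random graphs \cite{FC20}. Spectral and local expansion help even against adversarial errors \cite{AKK08,AIMS10}.

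\section{Technical overview}

This section is informal, and the later proofs do not rely on it.

\subsection{Natural attempts and where they break}

\paragraph{Propagating labels.} One can fix a label and propagate it along a tree. An edge is then violated only if the cycle that it closes contains a noisy edge. On a graph of high girth these cycles have length $\Omega(\log n)$, so the resulting bound is no better than $p\log n$.

\paragraph{A union bound over vector solutions.} The analyses in \cite{KMM11,MMV15} show that no vector solution can stretch the noisy edges much more than the others. There are $2^{\Omega(n)}$ solutions to consider, which is affordable only if $m\gg n$. On a cubic graph the statement is false: moving one endpoint of each noisy edge makes about a third of the stretched edges noisy.

\paragraph{Powering the graph.} Replacing edges by short walks makes the degree large, but destroys independence. An edge incident to $a$ lies on a constant fraction of the walks that leave $a$. The vector of $a$ can therefore still adapt to the noise next to it.

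\subsection{Our approach}

We do pass to a system of walks, which we call \emph{links}, and deal with the dependence directly. Suppose that each link meets the noise with probability about $q$. We solve a semidefinite program on the links and look at the vectors $\psi_a$ of the planted labels.

\paragraph{Multiplying the errors.} Let $\delta_\gamma$ be the angle between the planted vectors at the ends of a link $\gamma$. Rotating all planted vectors to a common new direction gains about $\delta_\gamma^2$ on a clean link and loses at most about $\delta_\gamma$ on a noisy one. If the noise were independent of the angles, optimality would give
\[
\sum_\gamma\delta_\gamma^2\;\lesssim\sum_{\gamma\text{ noisy}}\delta_\gamma\;\approx\; q\sum_\gamma\delta_\gamma .
\]
The right-hand side is the noise rate times the error of the embedding. The inequality forces a typical angle of $q$, where the worst-case analysis gives $\sqrt q$.

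\paragraph{Comparing a vertex with its neighbors.} The angles do depend on the noise. However, the median $\mu_a$ of the vectors of the many neighbors of $a$ can be estimated from a small sample of vertices, so a union bound over medians is affordable. It remains to handle the gap between $\psi_a$ and $\mu_a$. If the gap is comparable to the noise on the links of $a$, we call $a$ \emph{explained} and rotate $\mu_a$ in place of $\psi_a$. These gaps average to $O(q)$. If the gap is much larger, the clean links of $a$ gain more from the rotation than its noisy links can lose. The two cases play the roles that mislabeled vertices and spectral impostors play in \cite{FKK25}.

\paragraph{Finding the links.} Let $r$ be the radius at which the ball around a vertex reaches $K=\mathrm{poly}(1/p)$ vertices. We partition the graph at this local scale, which cuts an edge with probability $O(\log K)/r$. Each cut edge yields links of length $O(r)$, so $q=O(pr)$. The radius cancels in the product, leaving $O(p\log K)$ per edge. Where $r$ exceeds $1/p$, the cut edges are few enough to give up.

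\section{Preliminaries and notation}

\paragraph{Graph notation.} Graphs may have parallel edges but no loops, and logarithms are natural. For a walk $\gamma$ from $a$ to $b$, written $\gamma:a\to b$, let $\sigma_\gamma$ be the composition of the permutations along $\gamma$. A walk is \emph{clean} if it avoids $B$. In that case $\sigma_\gamma(x^*_a)=x^*_b$.

\paragraph{Angles.} The angle $\angle(y,y')\in[0,\pi]$ is a metric on unit vectors, and $\frac2\pi\angle(y,y')\le|y-y'|\le\angle(y,y')$. For a standard Gaussian vector $g$, the signs of $\ip gy$ and $\ip g{y'}$ differ with probability $\angle(y,y')/\pi$. As is customary, we ignore finite-precision issues in handling vectors and Gaussians.

\begin{fact}[Maximal form of Hoeffding's inequality]\label{fact:max}
Let $I_1,\dots,I_m$ be independent $\{0,1\}$-valued variables, and let $\mathcal N\subseteq[0,C]^m$ be finite and nonempty. Then $\E\max_{c\in\mathcal N}\sum_f(I_f-\E I_f)c_f\le C\sqrt{m\log|\mathcal N|/2}$.
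\end{fact}

\begin{fact}[Expanders of every size \cite{PY91,Din07}]\label{fact:exp}
There is a constant $d_0$ such that for every $s$ one can construct, in time polynomial in $s$, a multigraph on $s$ vertices of maximum degree at most $d_0$ in which every set $S$ with $|S|\le s/2$ has at least $|S|$ outgoing edges.
\end{fact}

\section{Setting and basic objects}\label{sec:setting}

We first pass to bounded degree. The proof is standard and appears in Appendix~\ref{app}.

\begin{lemma}[Degree reduction]\label{lem:degree}
There are a constant $\Delta$ and a polynomial-time map from games in (IM) with $m$ edges to games in (IM) with the same $k$ and $p$, at most $\Delta m$ edges, maximum degree at most $\Delta$, and no isolated vertices. From any labeling of the new game one can compute a labeling of the old game with at most twice as many violations.
\end{lemma}

\noindent
Theorem~\ref{thm:main} is trivial when $p$ exceeds a constant. In Sections~\ref{sec:setting}--\ref{sec:round} we therefore work in the setting of Table~\ref{tab:setting}.

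\begin{table}[h]
\centering
\fbox{\begin{tabular}{ll}
$G$ has maximum degree at most $\Delta$, and $n\le2m$ & $p\le1/(\Delta+2)$\\
$K=\lceil p^{-16}\rceil$: number of anchors per center & $R=\lceil1/p\rceil$: largest radius\\
$L=26R$: bound on the length of a link & $\Lambda=1/p+2$: bound on the load of an edge
\end{tabular}}
\caption{Assumptions and parameters. Note that $L,\Lambda=O(1/p)$ and $K>\Delta+1$.}\label{tab:setting}
\end{table}

\begin{definition}[Embedding]
An embedding $\psi$ assigns to each vertex $v$ orthonormal vectors $\psi_{v,1},\dots,\psi_{v,k}$ in a common Euclidean space. Its planted vectors are $\psi_v=\psi_{v,x^*_v}$, and its planted length is
\[
\len(\psi)=\sum_{(u,v)\in E}\angle(\psi_u,\psi_v).
\]
\end{definition}

\noindent
The algorithm does not know which vectors are planted. It can nevertheless make the planted length small, and it can then exploit this.

\begin{thm}[Short embedding]\label{thm:embed}
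A randomized polynomial-time algorithm outputs an embedding $\widehat\psi$ with $\E[\len(\widehat\psi)]=O(p\log(1/p))\cdot m$.
\end{thm}

\begin{lemma}[Rounding]\label{lem:round}
Given a game and an embedding $\psi$, one can find in expected polynomial time a labeling $x$ with $\E[\viol(x)]=O(\sqrt{\log k})\cdot(\len(\psi)+|B|)$. Here the expectation is over the coins of the rounding alone.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:degree}, Theorem~\ref{thm:embed} and Lemma~\ref{lem:round} in turn, and use $\E|B|\le pm$.
\end{proof}

\noindent
The embedding will come from a semidefinite program on the following object.

\begin{definition}[Link system]\label{def:links}
A link system $\W$ is a finite family of walks in $G$, called links. Each link $\gamma$ has a weight $w_\gamma>0$ and a nominal length $\ell_\gamma\in[1,L]$, and takes at most $\ell_\gamma$ steps. Links come in pairs that are reversals of each other and have equal weights and equal nominal lengths. Let $w_{ab}$ be the total weight of the links $a\to b$, and let $D_a=\sum_bw_{ab}$. We require:
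\begin{enumerate}
\item[(L1)] the total weight $W=\sum_\gamma w_\gamma$ is at most $2m$;
\item[(L2)] $w_{ab}\le D_a/K$ for all $a,b$;
\item[(L3)] the load $\sum_{\gamma\ni f}w_\gamma$ of every edge $f$ is at most $\Lambda$.
\end{enumerate}
An embedding is \emph{near-optimal} for $\W$ if its value
\begin{equation}\label{eq:sdp}
\sum_{\gamma:a\to b}w_\gamma\sum_{i\in[k]}\ip{\psi_{a,i}}{\psi_{b,\sigma_\gamma(i)}}
\end{equation}
is within $p^2m$ of the maximum over all embeddings, in any dimension.
\end{definition}

\noindent
Maximizing \eqref{eq:sdp} is a semidefinite program, so a near-optimal embedding can be found in polynomial time.

\section{Near-optimal embeddings are short on links}\label{sec:core}

In this section we fix a link system that does not depend on $B$, and prove the following.

\begin{thm}[Planted angles on links]\label{thm:core}
Let $\psi$ be near-optimal for $\W$. It may depend arbitrarily on $B$ and on the game. Then
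\[
\E\sum_{\gamma:a\to b}w_\gamma\ell_\gamma\,\angle(\psi_a,\psi_b)=O(p)\cdot\Big(\sum_\gamma w_\gamma\ell_\gamma^2+m\Big).
\]
\end{thm}

\paragraph{Notation.} Let $U=\{a:D_a>0\}$, and let $P_{ab}=w_{ab}/D_a$ be the transition matrix on $U$. For a function $F$ on links and a function $h$ on $U$, set
\[
\|F\|^2=\sum_\gamma w_\gamma F_\gamma^2,\qquad\|h\|^2=\sum_aD_ah_a^2,\qquad\av(F)_a=\frac1{D_a}\sum_{\gamma\text{ from }a}w_\gamma F_\gamma .
\]
Since $w_{ab}=w_{ba}$, evaluating $h$ at the start or at the end of each link gives a function of norm $\|h\|$. By Jensen's inequality, $\|\av(F)\|\le\|F\|$ and $\|Ph\|\le\|h\|$.

We measure the noise by
\[
X_\gamma=\#\{f\in B:f\in\gamma\},\qquad Y=\av(X),\qquad Z_\gamma=X_\gamma+Y_a+Y_b\quad(\gamma:a\to b),
\]
and write $\bar X,\bar Y,\bar Z$ for their expectations. Let $q_\gamma=p\ell_\gamma$ and $Q=\|q\|$. Since $\bar X\le q$,
\begin{equation}\label{eq:means}
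\|P\bar Y\|\le\|\bar Y\|\le Q,\qquad\|\bar Z\|\le3Q .
\end{equation}
Finally, let $\theta_{af}$ be the fraction of the weight leaving $a$ that is carried by links through the edge $f$. Then
\begin{equation}\label{eq:theta}
Y_a=\sum_{f\in B}\theta_{af},\qquad\sum_f\theta_{af}\le L,\qquad\sum_aD_a\theta_{af}\le\Lambda .
\end{equation}

\subsection{What independence provides}

The variable $Y_a$ need not be concentrated, but its average over the neighbors of a vertex is.

\begin{lemma}[Neighborhoods see typical noise]\label{lem:PY}
$\E\|PY\|^2\le Q^2+O(p^2m)$.
\end{lemma}

\begin{proof}
We have $(PY)_a=\sum_{f\in B}c_{af}$, where $c_{af}=\sum_bP_{ab}\theta_{bf}$. By (L2), $w_{ab}=w_{ba}\le D_b/K$. Hence \eqref{eq:theta} gives $D_ac_{af}\le\Lambda/K$ and $\sum_fc_{af}\le L$. By independence,
\[
D_a\mathrm{Var}[(PY)_a]\le p\sum_fD_ac_{af}^2\le p\Lambda L/K .
\]
Summing over $a$ and using \eqref{eq:means}, we get $\E\|PY\|^2\le Q^2+np\Lambda L/K$.
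\end{proof}

\noindent
Next we show that the noise cannot correlate with angles that have been averaged over neighbors. For unit vectors $(\psi_a)_{a\in U}$ and a link $\gamma:a\to b$, define
\[
F_\gamma(\psi)=\sum_{a',b'}P_{aa'}P_{bb'}\,\angle(\psi_{a'},\psi_{b'}),\qquad
\Xi=\sup_\psi\sum_\gamma w_\gamma(Z_\gamma-\bar Z_\gamma)F_\gamma(\psi).
\]
The supremum is over all families of unit vectors. Thus $\Xi\ge0$, and $\Xi$ depends only on $\W$ and $B$.

\begin{lemma}[Noise does not follow averaged angles]\label{lem:Xi}
$\E[\Xi]=O(p^2m)$.
\end{lemma}

\begin{proof}
We reduce to signs, approximate the averaged signs by a small family, and bound the maximum over that family. For $h\in[-1,1]^U$ let
\[
\Phi(h)=\sum_{\gamma:a\to b}w_\gamma(Z_\gamma-\bar Z_\gamma)(1-h_ah_b).
\]
If $\xi_a$ is the sign of $\ip g{\psi_a}$ for a Gaussian $g$, then $F_\gamma(\psi)=\frac\pi2\E_g[1-(P\xi)_a(P\xi)_b]$. Therefore $\Xi\le\frac\pi2\max_{\xi\in\{\pm1\}^U}\Phi(P\xi)$.

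Let $\kappa=K^{-1/2}\le p^8$. For $S\subseteq U$ and signs $\xi$ on $S$, let $h^{S,\xi}_a$ be the number $\kappa^{-1}\sum_{b\in S}P_{ab}\xi_b$, clipped to $[-1,1]$. Let $\mathcal N$ consist of all such functions with $|S|\le3\kappa n$. Then
\[
|\mathcal N|\le\sum_{j\le3\kappa n}\binom nj2^j\le\kappa^{-3\kappa n}(1+2\kappa)^n,
\qquad\text{so}\qquad\log|\mathcal N|=O(\kappa\log(1/\kappa)\,m).
\]
Fix $\xi\in\{\pm1\}^U$, and put each vertex of $U$ into $S$ independently with probability $\kappa$. Before clipping, $h_a^{S,\xi}$ has mean $(P\xi)_a$. By (L2) its variance is at most $\kappa^{-1}\sum_bP_{ab}^2\le1/(\kappa K)=\kappa$. Clipping does not increase the error. Applying Markov's inequality to both $|S|$ and the error shows that some $h\in\mathcal N$ has $\|h-P\xi\|^2\le3\kappa W$. Since $|Z_\gamma-\bar Z_\gamma|\le3L$, Cauchy--Schwarz gives
\[
|\Phi(h)-\Phi(P\xi)|\le6L\sqrt W\,\|h-P\xi\|=O(Lm\sqrt\kappa).
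\]

For fixed $h$ we can write $\Phi(h)=\sum_f(\mathbf 1_{f\in B}-\Pr[f\in B])\,c_f$, where
\[
c_f=\sum_{\gamma:a\to b}w_\gamma(\mathbf 1_{f\in\gamma}+\theta_{af}+\theta_{bf})(1-h_ah_b)\in[0,6\Lambda]
\]
by (L3) and \eqref{eq:theta}. Fact~\ref{fact:max} now yields
\[
\E[\Xi]=O\Big((L+\Lambda)\,m\sqrt{\kappa\log(1/\kappa)}\Big)=O\Big(p^3\sqrt{\log(1/p)}\;m\Big)=O(p^2m).\qedhere
\]
\end{proof}

\subsection{What optimality provides}

The next lemma holds for every $B$ and every game. We are free to choose the vectors $y_a$ in it.

\begin{lemma}[Rotation]\label{lem:rotate}
Let $\psi$ be near-optimal, and let $(y_a)_{a\in U}$ be unit vectors in the same space. Put $s_a=\angle(y_a,\psi_a)$, and put $\delta_\gamma=\angle(y_a,y_b)$ for $\gamma:a\to b$. Then
\[
\|\delta\|^2\le20\sum_{\gamma:a\to b}w_\gamma\delta_\gamma(X_\gamma+s_a+s_b)+5p^2m .
\]
\end{lemma}

\begin{proof}
Add one coordinate to the space, and define the linear isometry
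\[
T_az=\big(z-\ip z{y_a}y_a,\ \ip z{y_a}\big),
\]
which sends $y_a$ to the new coordinate direction. The vectors $T_a\psi_{a,i}$ form an embedding. Let $\Gamma_\gamma$ be the resulting increase of the inner sum in \eqref{eq:sdp} for the link $\gamma$. By near-optimality, $\sum_\gamma w_\gamma\Gamma_\gamma\le p^2m$.

Fix $\gamma:a\to b$, and consider the bilinear form
\[
\M(z,z')=\sum_i\ip{\psi_{a,i}}z\ip{\psi_{b,\sigma_\gamma(i)}}{z'} .
\]
By Cauchy--Schwarz and Bessel's inequality, $|\M(z,z')|\le|z||z'|$. Put $\nu=y_b-y_a$ and $d=|\nu|\le2$, so that $1+\ip{y_a}{y_b}=2-d^2/2$. Expanding the inner products gives
\begin{align*}
\Gamma_\gamma&=(1+\ip{y_a}{y_b})\,\M(y_a,y_b)-\M(y_a,y_a)-\M(y_b,y_b)\\
&=\M(y_a,\nu)-\M(\nu,y_b)-\tfrac{d^2}2\M(y_a,y_b).
\end{align*}
For every link this implies $\Gamma_\gamma\ge-2d-d^2/2\ge d^2/2-4d$.

If $\gamma$ is clean, then $\sigma_\gamma(x^*_a)=x^*_b$. Orthonormality then gives $\M(\psi_a,\nu)=\ip{\psi_b}\nu$ and $\M(\nu,\psi_b)=\ip{\psi_a}\nu$. We also have $\ip{y_b}\nu=-\ip{y_a}\nu=d^2/2$, as well as $|y_a-\psi_a|\le s_a$ and $|y_b-\psi_b|\le s_b$. Hence each of $\M(y_a,\nu)$ and $-\M(\nu,y_b)$ is at least $d^2/2-(s_a+s_b)d$. It follows that $\Gamma_\gamma\ge d^2/2-2(s_a+s_b)d$.

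A link that is not clean has $X_\gamma\ge1$. Since $\frac2\pi\delta_\gamma\le d\le\delta_\gamma$, in both cases
\[
\Gamma_\gamma\ge\tfrac15\delta_\gamma^2-4\delta_\gamma(X_\gamma+s_a+s_b).
\]
Summing over the links proves the lemma.
\end{proof}

\subsection{Analysis}

We now choose the vectors $y_a$ by comparing each vertex with its neighbors.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Fix $B$, the game and $\psi$. Write $F=F(\psi)$, formed from the planted vectors, and $\beta=\|PY\|$.

\paragraph{Medians.} For a unit vector $z$ let $\disp_a(z)=\sum_{a'}P_{aa'}\angle(z,\psi_{a'})$, and let $\mu_a$ be a unit vector that minimizes it. Averaging the triangle inequality gives
\begin{equation}\label{eq:med1}
\angle(z,\mu_a)\le\disp_a(z)+\disp_a(\mu_a)\le2\,\disp_a(z).
\end{equation}
For $\gamma:a\to b$ we have $\disp_a(\mu_a)\le\sum_{b'}P_{bb'}\disp_a(\psi_{b'})=F_\gamma$, and likewise for $b$. Thus
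\begin{equation}\label{eq:med2}
\angle(\mu_a,\mu_b)\le\disp_a(\mu_a)+F_\gamma+\disp_b(\mu_b)\le3F_\gamma .
\end{equation}

\paragraph{Explained vertices.} Let $M=640$. Call $a$ \emph{explained} if $\angle(\psi_a,\mu_a)\le MY_a$. Set $y_a=\mu_a$ if $a$ is explained, and $y_a=\psi_a$ otherwise. Let $s$ and $\delta$ be as in Lemma~\ref{lem:rotate}, and put $\chi_a=\angle(y_a,\mu_a)$. Checking the two cases gives
\begin{equation}\label{eq:cases}
s_a\le MY_a,\qquad s_a\chi_a=0,\qquad Y_a\chi_a\le\chi_a^2/M .
\end{equation}
Let $h=\av(\delta)+Ps$ and $\rho=\|\delta\|+M\beta$, so that $\|h\|\le\rho$. The triangle inequality gives $\disp_a(y_a)\le h_a$. It follows that $F_\gamma\le h_a+\delta_\gamma+h_b$, and by \eqref{eq:med1} that $\chi_a\le2h_a$. Therefore
\begin{equation}\label{eq:norms}
\|F\|\le3\rho,\qquad\|\chi\|\le2\rho .
\end{equation}

\paragraph{Bounding the loss of the rotation.} By \eqref{eq:med2}, $\delta_\gamma\le3F_\gamma+\chi_a+\chi_b$. We substitute this into the sum in Lemma~\ref{lem:rotate}. By \eqref{eq:cases}, \eqref{eq:means} and \eqref{eq:norms}, the term $3F_\gamma$ contributes at most
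\[
3M\sum_\gamma w_\gamma F_\gamma Z_\gamma\le3M\big(\|F\|\,\|\bar Z\|+\Xi\big)\le27M\rho Q+3M\Xi .
\]
Pairing each link with its reversal and using \eqref{eq:cases}, the terms $\chi_a+\chi_b$ contribute
\[
2\sum_aD_a\chi_a\big(Y_a+s_a+(Ps)_a\big)\le\frac2M\|\chi\|^2+2M\|\chi\|\beta\le\frac8M\rho^2+4M\rho\beta .
\]
Lemma~\ref{lem:rotate} therefore gives
\[
\rho^2\le2\|\delta\|^2+2M^2\beta^2\le\frac{320}M\rho^2+O\big(\rho Q+\rho\beta+\beta^2+\Xi+p^2m\big).
\]
Since $320/M=1/2$, we conclude that $\|\delta\|^2\le\rho^2=O(Q^2+\beta^2+\Xi+p^2m)$.

\paragraph{Taking expectations.} By Lemmas~\ref{lem:PY} and~\ref{lem:Xi}, $\E\|\delta\|^2=O(Q^2+p^2m)$. By \eqref{eq:cases}, $\angle(\psi_a,\psi_b)\le\delta_\gamma+M(Y_a+Y_b)$. Cauchy--Schwarz and \eqref{eq:means} then give
\[
\E\sum_{\gamma:a\to b}w_\gamma q_\gamma\angle(\psi_a,\psi_b)\le Q\,\E\|\delta\|+2MQ\|\bar Y\|=O(Q^2+p^2m).
\]
Dividing by $p$ proves the theorem.
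\end{proof}

\section{Short embeddings on arbitrary graphs}\label{sec:links}

In this section we prove Theorem~\ref{thm:embed}. The link system is built from $G$, $p$ and the coins of the algorithm, without looking at the permutations. It is therefore independent of $B$.

\subsection{Clustering at the local scale}\label{sec:cluster}

Let $H$ be a spanning subgraph of $G$. In this subsection all distances are measured in $H$, and $N_t(v)$ is the ball of radius $t$ around $v$. Fix a shortest path for every ordered pair of connected vertices.

\paragraph{Radii and anchors.} Let $r(v)$ be the least integer $t\ge0$ such that $|N_t(v)|\ge K$ or $t=R$. Then $2\le r(v)\le R$, and $r$ changes by at most $1$ along an edge. Call $z$ \emph{rich} if $|N_{r(z)}(z)|\ge K$. In that case fix a set $\Anc(z)\subseteq N_{r(z)}(z)$ of exactly $K$ \emph{anchors}. If $z$ is not rich, then $r(z)=R$, and we set $\Anc(z)=\{z\}$.

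\paragraph{Clusters.} Order the vertices uniformly at random. Let $t_0=0$, and for $j\ge1$ draw $t_j$ independently and uniformly from $\{2^{j-1},\dots,2^j-1\}$. Define
\[
z_j(v)=\text{the first vertex of }N_{t_j}(v),\qquad J(v)=\max\{j:t_j\le r(v)-2\}.
\]
The \emph{center} of $v$ is $z(v)=z_{J(v)}(v)$, and the \emph{cluster} of $v$ is the pair $(J(v),z(v))$. The \emph{ascent} of $v$ is the walk that visits $v=z_0(v),z_1(v),\dots,z(v)$ along the fixed paths. Its part up to $z_j(v)$ has length at most $2\sum_{i\le j}t_i<2^{j+2}$. The definition of $J(v)$ and the bound $\mathrm{dist}(v,z(v))\le r(v)$ give
\begin{equation}\label{eq:scales}
2^{J(v)-1}\le r(v)\le2^{J(v)+1},\qquad r(z(v))\le2r(v).
\end{equation}
So the ascent, followed by the fixed path from $z(v)$ to any of its anchors, has length at most $10r(v)$.

\paragraph{Three types of edges.} For an edge $e=(u,v)$ of $H$ let $r_e=\min\{r(u),r(v)\}$.
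\begin{itemize}
\item The edge is \emph{inner} if $u$ and $v$ have the same cluster. Let $j<J(u)$ be the largest index with $z_j(u)\ne z_j(v)$. The two ascents coincide from $z_{j+1}(u)$ on. We call their parts before this point the \emph{route} of $e$. It has at most $\ell_e:=2^{j+4}$ edges.
\item The edge is a \emph{bridge} if the clusters differ and both centers are rich. Each pair $(a,b)\in\Anc(z(u))\times\Anc(z(v))$ defines a \emph{link of $e$}. This link follows the fixed path backwards from $a$ to $z(u)$, descends the ascent of $u$, crosses $e$, climbs the ascent of $v$, and continues to $b$. Its length is at most $20r_e+11\le\ell_e:=26r_e\le L$.
\item Otherwise the edge is \emph{lost}, and $\ell_e:=0$.
\end{itemize}

\begin{lemma}[Routes and links are short on average]\label{lem:cluster}
Every edge $e$ of $H$ satisfies $\E[\ell_e]=O(\log K)$ and $\Pr[e\text{ is lost}]=O(\log K)/R$.
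\end{lemma}

\begin{proof}
Let $e=(u,v)$ and $n_t=|N_t(u)\cup N_t(v)|$. For $t\le r_e-2$ we have $n_t\le|N_{t+1}(u)|<K$. Let $\mathcal D_j$ be the event that $t_j\le r_e-2$ and $z_j(u)\ne z_j(v)$.

Condition on $t_j=t\ge1$. The two balls have the same first vertex whenever the first vertex of their union lies in their intersection. That intersection contains $N_{t-1}(u)\cup N_{t-1}(v)$. Hence $z_j(u)\ne z_j(v)$ with probability at most $1-n_{t-1}/n_t\le\log(n_t/n_{t-1})$. Summing over $j$,
\begin{equation}\label{eq:tele}
\sum_{j\ge0}2^j\Pr[\mathcal D_j]\le1+2\sum_{t=1}^{r_e-2}\log\frac{n_t}{n_{t-1}}\le1+2\log K .
\end{equation}
An inner edge has $\ell_e=2^{j+4}$ for some $j$ for which $\mathcal D_j$ holds. So the inner case contributes $O(\log K)$ to $\E[\ell_e]$.

Suppose next that $e$ is not inner and $J(u)=J(v)=j$. Then $\mathcal D_j$ holds, and $r_e\le2^{j+1}$ by \eqref{eq:scales}. By \eqref{eq:tele} this case has probability $O(\log K)/r_e$. The remaining case, $J(u)\ne J(v)$, requires $t_j=r_e-1$ for some $j$. Only one $j$ is possible, and it has $2^j\ge r_e$, so this case has probability at most $2/r_e$. Altogether
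\[
\Pr[e\text{ is not inner}]=O(\log K)/r_e ,
\]
so the bridge case also contributes $O(\log K)$ to $\E[\ell_e]$.

Finally, if $e$ is lost, then one of the two centers has $r=R$. By \eqref{eq:scales} one endpoint has $r\ge R/2$, and so $r_e\ge R/4$. The last display gives the second claim.
\end{proof}

\subsection{The algorithm}

A single clustering may send many links through one edge. We therefore average over $m$ clusterings, and retire an edge as soon as its load becomes large.

\begin{algorithm}[h]
\caption{Short embedding}\label{alg:embed}
\begin{algorithmic}[1]
\State \textbf{Input:} a game and $p$, as in Table~\ref{tab:setting}
\State $H_1\gets G$ and $\W\gets\emptyset$
\For{$\iota=1,\dots,m$}
  \State Sample a clustering of $H_\iota$ as in Section~\ref{sec:cluster}
  \For{every bridge $e$}
    \State Add the $K^2$ links of $e$ and their reversals to $\W$, with $\ell_\gamma=\ell_e$ and $w_\gamma=1/(mK^2\ell_e)$
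  \EndFor
  \State $H_{\iota+1}\gets$ the spanning subgraph formed by the edges whose load in $\W$ is below $1/p$
\EndFor
\State $\psi\gets$ a near-optimal embedding for $\W$
\State Choose a round $\iota$ uniformly at random, and use its clustering from now on
\State For every cluster, independently choose a uniformly random anchor of its center
\For{every vertex $v$}
  \State $a(v)\gets$ the anchor chosen for the cluster of $v$
  \State $\eta(v)\gets$ the ascent of $v$, followed by the fixed path to $a(v)$
  \State $\widehat\psi_{v,i}\gets\psi_{a(v),\,\sigma_{\eta(v)}(i)}$ for all $i\in[k]$
\EndFor
\State \Return $\widehat\psi$
\end{algorithmic}
\end{algorithm}

\begin{lemma}[The links form a link system]\label{lem:system}
The family $\W$ satisfies Definition~\ref{def:links}, and $\E\sum_\gamma w_\gamma\ell_\gamma^2=O(m\log K)$. Moreover, every $H_\iota$ misses at most $2pm$ edges of $G$.
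\end{lemma}

\begin{proof}
A bridge adds $2/m$ to $\sum_\gamma w_\gamma\ell_\gamma$, so a round adds at most $2$. Thus $W\le\sum_\gamma w_\gamma\ell_\gamma\le2m$, which is (L1). The loads sum to at most $\sum_\gamma w_\gamma\ell_\gamma$, so at most $2pm$ edges ever reach load $1/p$. A round uses only edges of load below $1/p$, and raises each load by at most $2$. This gives (L3).

The links that leave a vertex $a$ come in groups of $K$, with equal weights and distinct endpoints within each group. This gives (L2).

Finally, a bridge adds $2\ell_e/m$ to $\sum_\gamma w_\gamma\ell_\gamma^2$. Apply Lemma~\ref{lem:cluster} in each round, conditionally on the earlier rounds.
\end{proof}

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
If $K>n$, no vertex is rich and there are no links. Otherwise there are at most $2m^2n^2$ links. Only $O(\log R)$ of the radii $t_j$ are needed. So Algorithm~\ref{alg:embed} runs in polynomial time. Its output is an embedding, because each $\sigma_{\eta(v)}$ is a permutation. We bound $\angle(\widehat\psi_u,\widehat\psi_v)$ according to the type of $e=(u,v)$ in the chosen round.

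\paragraph{Retired and lost edges.} Each contributes at most $\pi$. By Lemmas~\ref{lem:cluster} and~\ref{lem:system}, their expected number is $2pm+O(m\log K)/R=O(pm\log K)$.

\paragraph{Inner edges.} If the route of $e$ is clean, its two parts carry $x^*_u$ and $x^*_v$ to the same label, namely the planted label of the vertex where they meet. From there on $\eta(u)$ and $\eta(v)$ are the same walk. Hence $\widehat\psi_u=\widehat\psi_v$, whether or not that common part is clean. The route is independent of $B$, so it fails to be clean with probability at most $p\ell_e$. By Lemma~\ref{lem:cluster}, inner edges contribute $O(pm\log K)$ in expectation.

\paragraph{Bridges.} Let $\gamma:a\to b$ be the link of $e$ with $a=a(u)$ and $b=a(v)$. If $\gamma$ is clean, then $\widehat\psi_u=\psi_a$ and $\widehat\psi_v=\psi_b$. So in all cases
\[
\angle(\widehat\psi_u,\widehat\psi_v)\le\angle(\psi_a,\psi_b)+\pi X_\gamma .
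\]
The endpoints of a bridge lie in different clusters, which choose their anchors independently. Given $\W$, the game and $\psi$, a particular link of a particular bridge and round is therefore selected with probability $1/(mK^2)=w_\gamma\ell_\gamma$. Conditionally on the $m$ clusterings, Theorem~\ref{thm:core} and $\E X_\gamma\le p\ell_\gamma$ bound the expected contribution of the bridges by
\[
\E\sum_{\gamma:a\to b}w_\gamma\ell_\gamma\big(\angle(\psi_a,\psi_b)+\pi X_\gamma\big)=O(p)\cdot\Big(\sum_\gamma w_\gamma\ell_\gamma^2+m\Big).
\]
By Lemma~\ref{lem:system} this has expectation $O(pm\log K)$. Since $\log K=O(\log(1/p))$, the theorem follows.
\end{proof}

\section{From an embedding to a labeling}\label{sec:round}

Following \cite{KMM11}, we use a linear program to select promising labels, and Gaussian thresholds to round them. We include the proof because we need a bound that is linear in the angles.

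\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $\tau=\sqrt{2\log(2k)}$. Over all choices of a probability vector $\lambda_v$ on $[k]$ for each vertex $v$, minimize $\sum_e\mathrm{LP}_e$, where for $e=(u,v)$
\[
\mathrm{LP}_e=\sum_i\Big(|\lambda_{u,i}-\lambda_{v,\sigma_e(i)}|+\tau\,\lambda_{u,i}\,\angle(\psi_{u,i},\psi_{v,\sigma_e(i)})\Big).
\]
This is a linear program. The point masses at $x^*$ pay $\tau\angle(\psi_u,\psi_v)$ on an edge outside $B$, and at most $2+\pi\tau$ on an edge of $B$. So the optimum is $O(\tau)(\len(\psi)+|B|)$.

A \emph{trial} draws a standard Gaussian vector $g$ and a uniform $\zeta\in[0,1]$, and forms the sets
\[
S_v=\{i:\ip g{\psi_{v,i}}\ge\tau\text{ and }\lambda_{v,i}\ge\zeta\}.
\]
We run independent trials. Each vertex $v$ takes its label from the first trial in which $|S_v|=1$.

Let $\alpha$ be the probability that a standard Gaussian exceeds $\tau$. The usual tail bounds give $e^{-\tau^2/2}/(6\tau)\le\alpha\le e^{-\tau^2/2}=1/(2k)$. For fixed $v$ the variables $\ip g{\psi_{v,i}}$ are independent, so
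\[
\Pr[|S_v|=1]\ge\sum_i\lambda_{v,i}\,\alpha(1-k\alpha)\ge\alpha/2 .
\]
In particular, the expected number of trials is polynomial.

Consider two unit vectors at angle $\vartheta$, and project $g$ to a plane that contains them. The projection has norm at least $\tau$ with probability $e^{-\tau^2/2}$. Given its norm, the directions for which the two vectors pass the threshold form two arcs that differ by a rotation through $\vartheta$. Thus exactly one of them passes with probability at most $e^{-\tau^2/2}\vartheta/\pi\le2\alpha\tau\vartheta$.

The events $i\in S_u$ and $\sigma_e(i)\in S_v$ can differ in two ways. Either $\zeta$ falls between the two values of $\lambda$ and the vector with the larger value passes, or $\zeta$ is below both values and exactly one vector passes. Summing over $i$ gives $\Pr[\sigma_e(S_u)\ne S_v]\le2\alpha\,\mathrm{LP}_e$.

Now look at the first trial in which $|S_u|=1$ or $|S_v|=1$. If $\sigma_e(S_u)=S_v$ in that trial, both endpoints receive their labels in it, and $e$ is satisfied. So $e$ is violated with probability at most $2\alpha\,\mathrm{LP}_e/(\alpha/2)=4\,\mathrm{LP}_e$. Summing over the edges completes the proof.
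\end{proof}

\appendix
\section{Deferred proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:degree}}

Replace each vertex $v$ by a cloud of $\deg(v)$ copies, one for each incident edge. Connect each cloud by a graph from Fact~\ref{fact:exp}, and give the cloud edges the identity permutation. The new graph depends only on $G$. It has $2m$ vertices, none of them isolated, and maximum degree at most $\Delta=d_0+1$. Copying $x^*$ to the clouds satisfies every cloud edge. So the new game is in (IM), with cloud edges joining $B$ with probability zero.

Given a labeling of the new game, assign to $v$ a most frequent label in its cloud. Every other label class occupies at most half of the cloud, so it has at least as many outgoing cloud edges as vertices. All these edges are violated, and each is counted for at most two classes. Hence the number of copies that disagree with their vertex is at most twice the number of violated cloud edges. An original edge violated by the resulting labeling either was violated already or ends at such a copy, and each copy lies on one original edge. \qed

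\subsection{Proof of Proposition~\ref{prop:lower}}

Let $B$ be the set of flipped edges, viewed as a vector in $\mathbb F_2^E$. The sets of edges violated by the various labelings are exactly the elements of the coset of $B$ modulo the cut space of $G$. Let $B'$ be a smallest element of this coset, with ties broken by a fixed rule. Then $|B'|=\min_x\viol(x)$. Put $\varrho=\E|B'|/m\le p$.

Let $T$ be a spanning forest that is connected on each component of $G$. Then $|T|\le n\le2m/3$. Every nonempty cut meets $T$, so $B'$ and $B\cap T$ together determine $B$. Writing $\mathsf H$ for entropy and $\mathsf h$ for the binary entropy function,
\[
m\,\mathsf h(\varrho)\ge\mathsf H(B')\ge\mathsf H(B'\mid B\cap T)=(m-|T|)\,\mathsf h(p)\ge m\,\mathsf h(p)/3 .
\]
For $p\le1/2$ we have $\mathsf h(p/50)\le\frac p{50}\log\frac{50e}p<\frac p3\log\frac1p\le\mathsf h(p)/3$. Since $\mathsf h$ is increasing on $[0,1/2]$, it follows that $\varrho\ge p/50$. \qed

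\subsection{Proof of Corollary~\ref{cor:recovery}}

Let $x$ be the output, and let $S=\{v:x_v\ne x^*_v\}$. An edge satisfied by both $x$ and $x^*$ has either both endpoints or neither endpoint in $S$. So at most $\viol(x)+|B|$ edges leave $S$, and
\[
\min\{\vol(S),\vol(V\setminus S)\}\le(\viol(x)+|B|)/\varphi .
\]
For $k=2$, a global flip of $x$ exchanges $S$ with its complement. Taking expectations and applying Theorem~\ref{thm:main} proves the claim. \qed

\end{document}
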